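\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Sl}{\mathcal S}
\newcommand{\Reg}{\mathcal R}
\newcommand{\ma}{\mathfrak m}
\newcommand{\CD}{\mathrm{CD}}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Twisted rays and Klartag's conjecture]{Twisted Rays, Leaves of
Lipschitz Maps, and Klartag's Localization Conjecture}
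\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{leaf} of a $1$-Lipschitz map $u:\R^n\to\R^m$ is a maximal set on
which $u$ preserves distances. For $m=1$ the leaves are the rays of
optimal transport, and a log-concave measure has log-concave conditional
measures on them. Klartag conjectured that curvature bounds pass to the
leaves for every $m$, and Ciosmak confirmed this for leaves of
dimension $m$.

We decide the conjecture for leaves of every dimension $k\geq1$. It is
true if $k=m$ or $k\geq n-1$. In all other cases it is false, because
neighbouring leaves can twist around each other.

The effect of twisting is bounded independently of $n$. We prove that the
conditional measures of Lebesgue measure always have positive, locally
Lipschitz densities, which satisfy the conjectured concavity inequality
up to a factor $\kappa\geq2^{-(m-k)/2}$. We determine the optimal value
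of $\kappa$ for all $n$, $m$, and $k$.
\end{abstract}
\maketitle

\section{Introduction}

The objects of this paper are a $1$-Lipschitz map $u:\R^n\to\R^m$ and the
nonnegative function
\begin{equation}\label{def:Q}
  Q(x,y):=|x-y|^2-|u(x)-u(y)|^2 .
\end{equation}
A \emph{leaf} of $u$ is a set $\Sl\subset\R^n$ that is maximal with the
property that $Q=0$ on $\Sl\times\Sl$. Leaves are closed convex sets of
dimension at most $m$, and almost every point lies in exactly one of them
(Lemma~\ref{lem:leaves}). We ask how Lebesgue measure is distributed
along the leaves. The following subsections describe the origin of this
question and our answer.

\subsection{Localization along rays}
For $m=1$ the leaves of positive dimension are the \emph{transport rays}
of Monge's problem~\cite{CFM}. Peletier and R\"oger~\cite{PR} used these
rays to analyse a planar model of lipid bilayers. They parametrize the
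mass by $\psi(s,t)=\gamma(s)+t\theta(s)$, where $\gamma$ is a curve and
$\theta$ the ray direction. The Jacobian
\begin{equation}\label{eq:PR}
  \sin\beta(s)-t\alpha'(s)
\end{equation}
of this map is affine in $t$, with a slope given by the rate $\alpha'$ at
which the rays turn. Since rays do not cross, the zero of \eqref{eq:PR}
stays out of the ray. The distribution of mass along each ray is then
explicit, and a one-dimensional estimate converts the turning of the rays
into a bending energy.

In $\R^n$ the Jacobian is a polynomial in $t$ with real zeros, and the
density $h$ of Lebesgue measure along a ray has a concave $(n-1)$th root.
This is the Euclidean case of Klartag's needle decomposition~\cite{Kl}.
That theory extends the localization method of \cite{PW,GM,LS}, which
reduces an inequality with one integral constraint to a family of
one-dimensional inequalities; see \cite{CM} for nonsmooth spaces.

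\subsection{Several constraints: Klartag's conjecture}
To treat $m$ constraints at once, Klartag proposed to use the leaves of a
map into $\R^m$. Recall that a measure $e^{-V}\Ha^k$ on a $k$-dimensional,
relatively open convex set satisfies the curvature-dimension condition
$\CD(K,N)$, with $N\in[k,\infty]$, if $V$ is locally Lipschitz and
\begin{equation}\label{def:CD}
  V''\geq K+\frac{(V')^2}{N-k}
\end{equation}
in the sense of distributions along every line of unit speed. For $N=k$
this means that $V$ is constant and $K\leq0$. The condition
$\CD(0,\infty)$ is log-concavity.

\begin{conjecture}[{\cite[Chapter 6]{Kl}}]
If a measure on a convex subset of $\R^n$ satisfies $\CD(K,N)$, then so
does its conditional measure on the relative interior of almost every
leaf.
\end{conjecture}

For Lebesgue measure the claim is that the conditional measure on a leaf
of dimension $k<n$ has a density $h$ with $h^{1/(n-k)}$ concave. This
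special case implies the general one.

Ciosmak~\cite{Ci1} constructed the decomposition into leaves and proved
the conjecture for the leaves of dimension $k=m$. He also disproved a
companion conjecture on mass balance~\cite{Ci2}. Both papers leave open
the conditional measures on leaves of dimension $0<k<m$. To our knowledge
it was not known whether these are absolutely continuous, or even whether
they vanish on the relative boundaries.

\subsection{The main result: the price of twisting}
We show that for \emph{every} $1$-Lipschitz map, and on almost every leaf
of dimension $1\leq k<n$,
\begin{enumerate}
\item the conditional measure is carried by the relative interior, where
it has a positive, locally Lipschitz density $h$;
\item $h$ satisfies the measure contraction inequality of $\R^n$;
\item $h$ satisfies the conjectured concavity inequality up to an
explicit factor $\kappa=\kappa(n,m,k)\in[2^{-(m-k)/2},1]$.
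\end{enumerate}
Conversely, we construct maps which show that
\begin{enumerate}\setcounter{enumi}{3}
\item the factor $\kappa(n,m,k)$ is optimal for all $n$, $m$, and $k$.
\end{enumerate}
Since $\kappa=1$ exactly when $k=m$ or $k=n-1$, this decides the
conjecture in every case. It first fails for segments in $\R^3$ with
$m=2$, where $\kappa=\cos^2(\pi/8)$. On the other hand, the conditional
measures are always comparable to $\CD(K,N)$ measures, with a constant
that depends on $m$ alone. Theorem~\ref{the:main} and its corollaries
contain the precise statements.

\subsection{Strategy of the analysis and overview of the paper}
Our scheme resembles that of \cite{PR}: parametrize by rays, locate the zeros
of the Jacobian by a non-crossing argument, and finish with an estimate
in one variable. For $m\geq2$ the zeros are complex. Non-crossing,
applied to the graph of $u$, keeps them out of the \emph{disc} that has
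the ray as a diameter, and a bound on their total angle gives the value
of $\kappa$. We have no Lipschitz estimate for the directions of the
leaves, so the Jacobian is computed for an auxiliary transport problem
instead.

Section~\ref{sec:heur} gives an explicit counterexample.
Section~\ref{sec:leaves} contains the definitions and
Section~\ref{sec:main} the results. Section~\ref{sec:mtp} collects what
we need from optimal transport. The proof is outlined in
Section~\ref{sec:overview} and carried out in Sections~\ref{sec:lower}
and~\ref{sec:sharp}. Section~\ref{sec:disc} relates it to other work.

\begin{center}
\medskip
\textbf{Summary of notation}\\[2mm]
\begin{small}
\begin{tabular}{lll}
$Q$ & defect of $u$ from an isometry & \eqref{def:Q}\\
$\Reg$ & points that lie in exactly one leaf & Sec.~\ref{sec:leaves}\\
$\LL_\Sl$ & conditional Lebesgue measure on the leaf $\Sl$ &
  Def.~\ref{def:cond}\\
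$d$, $r$, $j$, $\kappa$ & codimensions and optimal constant &
  \eqref{def:drj}, \eqref{def:kappa}\\
$Z$, $C_z$, $\ell_z$ & parametrization of a sheaf of leaves &
  Def.~\ref{def:sheaf}\\
$Z_s$, $Z_s^\circ$, $\ma_s$ & leaves through a slice, and their mass &
  \eqref{def:Zs}, \eqref{def:ms}\\
$\kappa_\eta$ & approximation of $\kappa$ & \eqref{def:keta}
\end{tabular}
\end{small}
\end{center}

\section{Heuristics: the Jacobian along a ray}\label{sec:heur}

This section only serves as motivation, and the proofs do not depend on
it.

\subsection{Real and complex zeros}
Consider a smooth bundle of segments that join two parallel hyperplanes.
Let $M$ be the derivative of the map from initial point to end point. The
density of Lebesgue measure along a segment is proportional to
\begin{equation}\label{eq:jac}
  h(t)=\det\bigl((1-t)I+tM\bigr),\qquad 0\leq t\leq1 .
\end{equation}
In the plane $M$ is a number, and we recover the affine function
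\eqref{eq:PR}. Whenever the eigenvalues of $M$ are real and positive, $h$
has the conjectured concavity. A pair of eigenvalues $e^{\pm i\theta}$,
however, describes a bundle that twists by the angle $\theta$. It
contributes the factor $1$ at both ends and the factor
$\cos^2(\theta/2)$ in the middle, so that the bundle has a waist.

\subsection{A twisted bundle in three dimensions}
Such bundles do occur as leaves. For $\xi\in\R^2$ and $|t|\leq\frac14$
put $b=-2\xi_1\xi_2+t(8\xi_2^2-\xi_1^2)$ and
\[
  \psi(t,\xi)=\Bigl(t+\frac b4,\ \xi_1-t\xi_2,\ \xi_2+t\xi_1\Bigr),
  \qquad
  \chi(t,\xi)=\Bigl(t-\frac b4,\ \frac23\xi_1-3t\xi_2\Bigr).
\]
With $\zeta=\xi-\xi'$ a direct computation gives
\begin{multline*}
  |\psi(t,\xi)-\psi(t',\xi')|^2-|\chi(t,\xi)-\chi(t',\xi')|^2\\
  =(1+tt')|\zeta|^2-\bigl(\tfrac23\zeta_1-3t\zeta_2\bigr)
  \bigl(\tfrac23\zeta_1-3t'\zeta_2\bigr).
\end{multline*}
The right-hand side is affine in each of $t$ and $t'$. For $\zeta\neq0$
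it is positive at $t,t'=\pm\frac14$, and therefore in between. Hence
$u=\chi\circ\psi^{-1}$ is $1$-Lipschitz, and it is isometric exactly along
the segments $\xi=\text{const}$. The density on the central segment is
$1+t^2$, which is not log-concave, and the same failure occurs on all
nearby segments.

\section{Leaves and conditional measures}\label{sec:leaves}

We write $\ri\Sl$ for the relative interior of a convex set, and we put
$\Sl(y):=\{x:Q(x,y)=0\}$. The following facts are essentially contained
in \cite{Ci1}. We include their short proofs.

\begin{lemma}\label{lem:leaves}
Let $\Sl$ be a leaf.
\begin{enumerate}
\item $\Sl$ is closed and convex. The map $u$ is affine on $\Sl$, and so
is $Q(x,\cdot)$ for every $x\in\R^n$.
\item If $y\in\ri\Sl$, or if $y\in\Sl$ and $u$ is differentiable at $y$,
then $\Sl=\Sl(y)$. In particular no other leaf contains $y$.
\item Let $y\in\ri\Sl$, let $v$ be tangent to $\Sl$, and let $U$ be the
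linear part of $u|_\Sl$. Then
\[
  \bigl(u(y+\zeta)-u(y)\bigr)\cdot Uv=\zeta\cdot v+O(|\zeta|^2)
  \qquad\text{for }\zeta\in\R^n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(y_0,y_1)=0$ and $y_t=(1-t)y_0+ty_1$. Equality in the triangle
inequality shows that $u$ is affine on $[y_0,y_1]$. Apply the identity
\[
  |x-y_t|^2=(1-t)|x-y_0|^2+t|x-y_1|^2-t(1-t)|y_0-y_1|^2
\]
to these points and to their images. This gives
$Q(x,y_t)=(1-t)Q(x,y_0)+tQ(x,y_1)$, and (1) follows from the maximality
of $\Sl$ and the continuity of $Q$.

Let $Q(x,y)=0$. If $y\in\ri\Sl$, then the nonnegative affine function
$Q(x,\cdot)$ vanishes on all of $\Sl$, so that $x\in\Sl$. If $D=Du(y)$
exists, then $u(x)-u(y)=D(x-y)$, and $x-y$ lies in the kernel of the
nonnegative matrix $I-D^TD$. Since this kernel is a linear space, $Q$
vanishes on $\Sl(y)\times\Sl(y)$. This proves (2).

For (3) we may scale $v$ so that $y\pm v\in\Sl$. The two inequalities
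$Q(y+\zeta,y\pm v)\geq0$ then bound the error by $|\zeta|^2/2$.
\end{proof}

Let $\Reg$ be the set of points that lie in exactly one leaf. Its
complement consists of those $y$ for which $Q$ does not vanish on
$\Sl(y)\times\Sl(y)$. This complement is $\sigma$-compact, and it is a
null set by Rademacher's theorem. The map $y\mapsto\Sl(y)$ has a closed
graph, so it is a Borel map into the standard Borel space of closed
subsets of $\R^n$. There is a sequence of Borel selections that is dense
in each $\Sl(y)$ \cite[Theorem~12.13]{Ke}. Consequently the dimension,
the affine hull, and the relative interior of $\Sl(y)$ depend on
$y\in\Reg$ in a Borel way.

\begin{definition}\label{def:cond}
Let $\gamma=\rho\LL^n$ be the standard Gaussian measure, and let
$\gamma_\Sl$ be its conditional probabilities with respect to the map
$y\mapsto\Sl(y)$ on $\Reg$. The \emph{conditional Lebesgue measure} on a
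leaf $\Sl$ is $\LL_\Sl:=\rho^{-1}\gamma_\Sl$. The phrase `almost every
leaf' refers to the image of $\gamma$ under this map.
\end{definition}

Conditional measures are unique up to null sets of leaves. Therefore the
conditional probabilities $\mu_\Sl$ of any finite measure $\mu=f\LL^n$
are multiples of $f\LL_\Sl$. The cases $k=0$ and $k=n$ are trivial:
$\LL_\Sl$ is then a multiple of a Dirac mass or of $\LL^n|_\Sl$.

\section{Main results}\label{sec:main}

From now on $1\leq k\leq\min\{m,n-1\}$. We put
\begin{equation}\label{def:drj}
  d:=n-k,\qquad r:=m-k,\qquad j:=\min\bigl\{r,\,2\lfloor d/2\rfloor\bigr\},
\end{equation}
and
\begin{equation}\label{def:kappa}
  \kappa:=\begin{cases}
    2^{-j/2}&\text{if $j$ is even},\\
    2^{-(j-1)/2}\cos^2(\pi/8)&\text{if $j$ is odd}.
  \end{cases}
\end{equation}
In both cases $\kappa\geq2^{-(m-k)/2}$. For points $x_0,x_1$ we write
$x_t:=(1-t)x_0+tx_1$.

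\begin{theorem}\label{the:main}
The number $\kappa$ is the optimal concavity constant for leaves of
dimension $k$, in the following sense.
\begin{enumerate}
\item Let $u:\R^n\to\R^m$ be $1$-Lipschitz. For almost every leaf $\Sl$
of dimension $k$ we have
\[
  \LL_\Sl=h\,\Ha^k|_{\ri\Sl}
\]
with a positive, locally Lipschitz function $h$. For all
$x_0,x_1\in\ri\Sl$ and $t\in[0,1]$,
\begin{align}
  h(x_t)&\geq(1-t)^d\,h(x_0),\label{eq:mcp}\\
  h(x_t)&\geq\kappa\,\Bigl((1-t)h(x_0)^{1/d}+t\,h(x_1)^{1/d}\Bigr)^d .
  \label{eq:main}
\end{align}
\item For every $\kappa'>\kappa$ there are a $1$-Lipschitz map
$u:\R^n\to\R^m$ and a set of $k$-dimensional leaves of positive measure
with the following property. Each of these leaves contains relative
interior points $x_0,x_1\in B_2(0)$ such that
\begin{equation}\label{eq:fail}
  h(x_{1/2})<\kappa'\sqrt{h(x_0)h(x_1)} .
\end{equation}
\end{enumerate}
\end{theorem}

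\begin{remark}
Part (1) implies that the relative boundaries of all leaves together form
a Lebesgue null set. The exponent in \eqref{eq:mcp} is attained by the map
$u(x',x'')=(x',|x''|)$ on $\R^{k-1}\times\R^{d+1}$. The geometric mean in
\eqref{eq:fail} is at most the mean in \eqref{eq:main}. Hence the constant
$\kappa$ does not improve if we only ask for approximate log-concavity.
\end{remark}

\begin{corollary}\label{cor:comp}
Let $\mu=e^{-V}\LL^n$ be a finite measure on an open convex set that
satisfies $\CD(K,N)$ with $N\in[n,\infty]$. Put
$\Lambda:=\kappa^{-\lceil\log_2(k+1)\rceil}$. Then $\mu$-almost every leaf
of dimension $k$ carries a $\CD(K,N)$ measure $\bar\mu_\Sl$ with
\[
  \mu_\Sl\leq\bar\mu_\Sl\leq\Lambda\,\mu_\Sl .
\]
If $K>0$, then $\operatorname{Ent}_{\mu_\Sl}(f^2)\leq
\frac{2\Lambda}{K}\int|\nabla f|^2\,d\mu_\Sl$ for all Lipschitz $f$. The
number $\Lambda$ is bounded in terms of $m$ alone.
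\end{corollary}

\begin{proof}
Let $\varphi=h^{1/d}$. By \eqref{eq:main} and induction on $L$ we have
\[
  \varphi\Bigl(\sum t_ix_i\Bigr)\geq\kappa^{L/d}\sum t_i\varphi(x_i)
\]
for every convex combination of at most $2^L$ points. The concave envelope
$\bar\varphi$ is the supremum of the sums $\sum t_i\varphi(x_i)$ over
combinations of $k+1$ points \cite[Corollary~17.1.5]{Ro}. Therefore
$\bar h:=\bar\varphi^{\,d}$ satisfies $h\leq\bar h\leq\Lambda h$. Along
lines, $W=-\log\bar h$ satisfies $W''\geq(W')^2/d$. By the
Cauchy--Schwarz inequality,
\[
  (V+W)''\geq K+\frac{(V')^2}{N-n}+\frac{(W')^2}{n-k}
  \geq K+\frac{(V'+W')^2}{N-k}.
\]
We take $\bar\mu_\Sl=(\bar h/h)\mu_\Sl$. The logarithmic Sobolev
inequality follows from the Bakry--\'Emery criterion for $\bar\mu_\Sl$ and
the Holley--Stroock perturbation lemma~\cite[Chapter~5]{BGL}.
\end{proof}

\begin{corollary}
Let $1\leq k\leq\min\{m,n\}$. Klartag's conjecture holds for the
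$k$-dimensional leaves of all $1$-Lipschitz maps $\R^n\to\R^m$ if and only
if $k=m$ or $k\geq n-1$. In every other case there is a map for which the
conditional measures of the standard Gaussian fail to be log-concave on a
set of $k$-dimensional leaves of positive measure.
\end{corollary}

\begin{proof}
The case $k=n$ is trivial. If $k=m$ or $k=n-1$, then $j=0$ and
$\Lambda=1$. Otherwise $\kappa<1$, and we take $u$ from
Theorem~\ref{the:main}(2) with $\kappa<\kappa'<1$. For the map
$\varepsilon u(\cdot/\varepsilon)$, inequality \eqref{eq:fail} holds at
points of $B_{2\varepsilon}(0)$. If $\varepsilon$ is small, then the
Gaussian density $\rho$ varies on this ball by a factor less than
$1/\kappa'$, and $\rho h$ is not log-concave.
\end{proof}

\section{The mass transport problem}\label{sec:mtp}

Let $\mu_0,\mu_1$ be finite measures of equal mass on compact sets
$A_0,A_1\subset\R^d$, and let $c$ be continuous on $A_0\times A_1$. An
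\emph{optimal plan} minimizes $\int c\,d\pi$ among all measures $\pi$ with
marginals $\mu_0$ and $\mu_1$. A set $\Gamma$ is \emph{$c$-cyclically
monotone} if $\sum c(x_i,y_i)\leq\sum c(x_i,y_{i+1})$ for every finite
cycle of pairs $(x_i,y_i)\in\Gamma$. For $c(x,y)=-x\cdot y$ we simply say
\emph{cyclically monotone}. We use three standard results.

\begin{theorem}[{\cite[Theorems 4.1, 5.10, 5.20]{Vi},
\cite[Theorems 24.8, 31.5]{Ro}}]\label{the:ot}\
\begin{enumerate}
\item Optimal plans exist, and their supports are $c$-cyclically
monotone.
\item If $c_i\to c$ uniformly and $c$ has a unique optimal plan $\pi$,
then optimal plans for $c_i$ converge weakly to $\pi$.
\item If $\Gamma\subset\R^l\times\R^l$ is cyclically monotone, then there
is a convex function $\Psi$ on $\R^l$ with $1$-Lipschitz gradient such
that $x=\nabla\Psi(x+y)$ for all $(x,y)\in\Gamma$.
\end{enumerate}
\end{theorem}

In (3), $\Gamma$ lies in the subdifferential of a closed convex function
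$\Phi$, and $\Psi$ is the Legendre transform of $\Phi+\frac12|\cdot|^2$.

\begin{lemma}\label{lem:sym}
Let $F,G:\R^d\to\R^l$ be Lipschitz and let $E\subset\R^d$ be compact. If
the set $\{(F(p),G(p)):p\in E\}$ is cyclically monotone, then $DF^TDG$ is
symmetric and positive semidefinite almost everywhere in $E$.
\end{lemma}

\begin{proof}
Let $\Psi$ be as in Theorem~\ref{the:ot}(3), and put $H=F+G$ and
$\tilde F=\nabla\Psi\circ H$. Both maps are Lipschitz, and
$\tilde F\cdot\partial_aH=\partial_a(\Psi\circ H)$. In the sense of
distributions,
\[
  \partial_a\tilde F\cdot\partial_bH-\partial_b\tilde F\cdot\partial_aH
  =\partial_a(\tilde F\cdot\partial_bH)-\partial_b(\tilde F\cdot\partial_aH)
  =0,
\]
where the first equality follows by mollifying $H$. So $D\tilde F^TDH$ is
symmetric almost everywhere. Since $\tilde F=F$ on $E$, we have
$DF^TDG=D\tilde F^TDH-DF^TDF$ almost everywhere in $E$, and this matrix is
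symmetric. Finally, $(F(p')-F(p))\cdot(G(p')-G(p))\geq0$ for $p,p'\in E$.
This gives $DF\zeta\cdot DG\zeta\geq0$ for all $\zeta$ at every density
point of $E$ at which $F$ and $G$ are differentiable.
\end{proof}

\section{Overview of the proof of Theorem~\ref{the:main}}
\label{sec:overview}

\subsection{The lower bound}
We cut a family of nearly parallel leaves by $d$-dimensional slices that
are nearly orthogonal to them. Transport along the leaves from one slice
to another has cost zero for $Q$, and is therefore optimal. We replace $u$
by $\varrho u$ with $\varrho<1$. The optimal transport for the new cost is
parametrized by Lipschitz maps, and its derivative has the form
\begin{equation}\label{eq:M}
  M=(I-D_0^TD_1)^{-1}P .
\end{equation}
Here $P$ is symmetric and positive semidefinite, and $D_0,D_1$ are the
derivatives of $\varrho u$ within the two slices.

The eigenvalues of such a matrix lie in the closed right half-plane.
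Equivalently, the polynomial \eqref{eq:jac} has no zeros in the open disc
with diameter $[0,1]$. This gives \eqref{eq:mcp}. Moreover, $k$ of the $m$
directions in the target are taken up by the leaf itself, so that $D_0$
and $D_1$ are close to matrices of rank $r$. We show that the positive
arguments of the eigenvalues of $M$ then add up to at most $r\pi/4$, up to
a small error. This gives \eqref{eq:main}. Both estimates are uniform in
$\varrho$ and pass to the limit $\varrho\to1$.

\subsection{The upper bound}
Every matrix \eqref{eq:M} with $P$ positive definite is realized by an
explicit bundle of leaves. It then remains to choose matrices for which
the bound on the arguments is almost attained.

\section{Proof of the lower bound}\label{sec:lower}

Here we prove part (1) of Theorem~\ref{the:main}. Until the last step we
fix $\eta\in(0,\frac1{12}]$.

\subsection{Parametrization by leaves}

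\begin{definition}\label{def:sheaf}
Choose orthonormal coordinates $x=(s,\xi)\in\R^k\times\R^d$ and a point
$s_*\in\Q^k$. The associated \emph{sheaf} consists of all leaves of the
form
\[
  \Sl_z=\{(s,\ell_z(s)):s\in C_z\},
\]
where $C_z\subset\R^k$ is closed and convex, $s_*\in\Int C_z$, and
$\ell_z$ is affine with $\|\nabla\ell_z\|\leq\eta$. The leaf is labelled
by $z=\ell_z(s_*)$, and $Z\subset\R^d$ is the set of all labels.
\end{definition}

By Lemma~\ref{lem:leaves}(2) the label determines the leaf. By
Section~\ref{sec:leaves} the set $Z$ is Borel, and $\ell_z$ and $C_z$ are
Borel functions of $z$. Countably many sheaves contain all leaves of
dimension $k$, so we may work in one of them.

For $s\in\R^k$ we put
\begin{equation}\label{def:Zs}
  Z_s:=\{z:s\in C_z,\ (s,\ell_z(s))\in\Reg\},\qquad
  Z_s^\circ:=\{z:s\in\Int C_z\}\subset Z_s .
\end{equation}
The Borel map $\ell^s:z\mapsto\ell_z(s)$ is injective on $Z_s$, and so it
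maps Borel subsets of $Z_s$ to Borel sets. The mass that a family of
leaves occupies in the slice over $s$ is
\begin{equation}\label{def:ms}
  \ma_s(A):=\LL^d\bigl(\ell^s(A\cap Z_s)\bigr),\qquad A\subset Z .
\end{equation}
This is a $\sigma$-finite measure, and $\ma_{s_*}=\LL^d|_Z$. Let $\Omega$
be the set of points of $\Reg$ that lie in a leaf of the sheaf. By
Fubini's theorem,
\begin{equation}\label{eq:fubini}
  \int_\Omega f\,dx=\int_{\R^k}\int_Zf(s,\ell_z(s))\,d\ma_s(z)\,ds
\end{equation}
for all Borel functions $f\geq0$.

\begin{lemma}\label{lem:rank}
Let $z\in Z_s^\circ$, and suppose that $u(s,\cdot)$ is differentiable at
$\ell_z(s)$ with derivative $D\in\R^{m\times d}$. Then at most $r$
singular values of $D$ exceed $\eta$.
\end{lemma}

\begin{proof}
Let $v=(\sigma,\nabla\ell_z\,\sigma)$ be tangent to $\Sl_z$.
Lemma~\ref{lem:leaves}(3) gives $D^TUv=\nabla\ell_z\,\sigma$, so that
$|D^TUv|\leq\eta|v|=\eta|Uv|$. The vectors $Uv$ form a subspace of
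codimension $r$ in $\R^m$, and the claim follows from the min-max
principle.
\end{proof}

\subsection{The zeros of the Jacobian}
Put $\delta:=\arcsin(7\eta)$ and
\begin{equation}\label{def:keta}
  \kappa_\eta:=\min\biggl\{\prod_{i=1}^{\lfloor d/2\rfloor}
  \cos^2\frac{\theta_i}2\ :\ 0\leq\theta_i\leq\frac\pi2,\quad
  \sum_i\theta_i\leq\frac{r\pi}4+d\delta\biggr\}.
\end{equation}
The function $\log\cos(\theta/2)$ is concave and decreasing. The minimum
is therefore attained by making as many angles as possible equal to
$\pi/2$, and giving the remainder to one further angle if there is one.
In particular $\kappa_\eta\to\kappa$ as $\eta\to0$.

\begin{lemma}\label{lem:matrix}
Let $D_0,D_1\in\R^{m\times d}$ have operator norm less than one, let $P$
be symmetric and positive semidefinite, and let $M$ be given by
\eqref{eq:M}. Let $0<t<1$.
\begin{enumerate}
\item We have $|\det((1-t)I+tM)|\geq(1-t)^d$.
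\item Suppose that $P$ is positive definite, and that each of $D_0,D_1$
has at most $r$ singular values that exceed $\eta$. Then
\[
  |\det((1-t)I+tM)|\geq\kappa_\eta\bigl(1-t+t|\det M|^{1/d}\bigr)^d .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the Hermitian product, linear in the
first argument, and let $B=I-D_0^TD_1$. For $\xi\in\C^d$ put
\[
  \beta(\xi):=\langle B\xi,\xi\rangle=|\xi|^2-\langle D_1\xi,D_0\xi\rangle .
\]
Then
\begin{equation}\label{eq:rebeta}
  2\Real\beta(\xi)=\bigl(|\xi|^2-|D_0\xi|^2\bigr)
  +\bigl(|\xi|^2-|D_1\xi|^2\bigr)+|(D_0-D_1)\xi|^2 ,
\end{equation}
which is positive for $\xi\neq0$. If $M\xi=\lambda\xi$ with $\xi\neq0$,
then $\lambda=\langle P\xi,\xi\rangle/\beta(\xi)$. Hence
$\Real\lambda\geq0$ and $|1-t+t\lambda|\geq1-t$. This proves (1).

For (2), let $\Theta$ be the sum of the arguments of the eigenvalues of
$M$ in the open upper half-plane. We show in three steps that
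\begin{equation}\label{eq:Theta}
  \Theta\leq\frac{r\pi}4+d\delta .
\end{equation}
For $0<\theta<\pi/2$ let $n_\beta(\theta)$ be the largest dimension of a
subspace of $\C^d$ on which $\arg\beta(\xi)>\theta$ for all $\xi\neq0$.

\smallskip
\emph{Step 1: $\Theta\leq\int_0^{\pi/2}n_\beta(\theta)\,d\theta$.}
The real matrix $A=P^{-1/2}BP^{-1/2}$ is similar to $M^{-1}$. Its spectrum
is symmetric under conjugation, so $\Theta$ is also the sum of the
arguments of the eigenvalues of $A$ in the upper half-plane. Let $Y$ be
the sum of the corresponding generalized eigenspaces. Write $A|_Y=R+iT$
with $R$ and $T$ Hermitian on $Y$; by \eqref{eq:rebeta}, $R$ is positive
definite. Let $\tau_l$ be the eigenvalues of $R^{-1/2}TR^{-1/2}$.

For $0\leq\sigma\leq1$ the spectrum of $R+i\sigma T$ lies in the open
right half-plane. The sum of the arguments of its eigenvalues and the sum
$\sum_l\arctan(\sigma\tau_l)$ are two continuous arguments of
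$\det(R+i\sigma T)$, and both vanish at $\sigma=0$. Therefore
\[
  \Theta=\sum_l\arctan\tau_l
  \leq\int_0^{\pi/2}\#\{l:\tau_l>\tan\theta\}\,d\theta .
\]
The integrand is the dimension of a subspace of $Y$ on which
$\arg\langle A\xi,\xi\rangle>\theta$. Since
$\langle A\xi,\xi\rangle=\beta(P^{-1/2}\xi)$, it is at most
$n_\beta(\theta)$.

\smallskip
\emph{Step 2: reduction to rank $r$.}
Split the singular value decomposition as $D_i=D_i'+D_i''$, where $D_i'$
contains the singular values that are at most $\eta$. Define $\beta''$
like $\beta$, with $D_i''$ in place of $D_i$. Fix $\xi\neq0$ and write
$a=\Real\beta(\xi)$. By \eqref{eq:rebeta} we have
$|(D_0-D_1)\xi|^2\leq2a$ and
\[
  |D_i'\xi|^2\leq\frac{\eta^2}{1-\eta^2}\bigl(|\xi|^2-|D_i\xi|^2\bigr)
  \leq4\eta^2a .
\]
Since $\langle D_i'\xi,D_i\xi\rangle=|D_i'\xi|^2$,
\begin{align*}
  \beta''(\xi)-\beta(\xi)={}&\langle D_1'\xi,(D_0-D_1)\xi\rangle
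  +\langle(D_1-D_0)\xi,D_0'\xi\rangle\\
  &+|D_0'\xi|^2+|D_1'\xi|^2-\langle D_1'\xi,D_0'\xi\rangle .
\end{align*}
Thus
\[
  |\beta''(\xi)-\beta(\xi)|\leq(4\sqrt2\,\eta+12\eta^2)\,a
  \leq7\eta\,|\beta(\xi)| ,
\]
and the arguments of $\beta(\xi)$ and $\beta''(\xi)$ differ by at most
$\delta$. It follows that $n_\beta(\theta+\delta)\leq n_{\beta''}(\theta)$,
and so
\[
  \int_0^{\pi/2}n_\beta\,d\theta\leq d\delta
  +\int_0^{\pi/2}n_{\beta''}\,d\theta .
\]

\smallskip
\emph{Step 3: $n_{\beta''}(\theta)+n_{\beta''}(\pi/2-\theta)\leq r$.}
The matrix $(D_0'')^TD_1''$ is a real contraction of rank at most $r$. By
its singular value decomposition it equals $E_0^TE_1$, with real
$r\times d$ matrices $E_0,E_1$ of norm at most one. Put
$\omega=e^{i(\pi/2-\theta)}$, so that $\Real\omega=\sin\theta$. If
$\arg\beta''(\xi)>\theta$, then $\Real(\omega\beta''(\xi))<0$, that is,
\[
  \sin\theta\,|\xi|^2<\Real\langle\omega E_1\xi,E_0\xi\rangle .
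\]
We apply the identity
\[
  |x+\omega y|^2-|x-\bar\omega y|^2=4\sin\theta\,\Real\langle y,x\rangle
\]
with $x=E_0\xi$ and $y=\omega E_1\xi$, and obtain
$|(E_0+\omega^2E_1)\xi|>2\sin\theta\,|\xi|$. Define
\[
  L_\pm:=E_0\pm e^{-2i\theta}E_1 .
\]
Since $\omega^2=-e^{-2i\theta}$, we have shown that $L_-$ has at least
$n_{\beta''}(\theta)$ singular values larger than $2\sin\theta$. The same
statement for the angle $\pi/2-\theta$ concerns the matrix
$E_0+e^{2i\theta}E_1$, which is the complex conjugate of $L_+$. So $L_+$
has at least $n_{\beta''}(\pi/2-\theta)$ singular values larger than
$2\cos\theta$.

Hence $\C^r$ has two subspaces, of these two dimensions, on which
$|L_-^*q|^2>4\sin^2\theta\,|q|^2$ and $|L_+^*q|^2>4\cos^2\theta\,|q|^2$,
respectively, for $q\neq0$. But
\[
  |L_-^*q|^2+|L_+^*q|^2=2|E_0^Tq|^2+2|E_1^Tq|^2\leq4|q|^2 ,
\]
so the two subspaces intersect trivially. This proves Step~3. Integrating
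it gives $\int_0^{\pi/2}n_{\beta''}\,d\theta\leq r\pi/4$, and
\eqref{eq:Theta} follows.

\smallskip
To conclude, let $\lambda=|\lambda|e^{i\theta}$ be an eigenvalue of $M$.
Then
\[
  |1-t+t\lambda|\geq\Real\bigl(e^{-i\theta/2}(1-t+t\lambda)\bigr)
  =\cos(\theta/2)\,(1-t+t|\lambda|).
\]
The nonreal eigenvalues form at most $\lfloor d/2\rfloor$ conjugate pairs.
By \eqref{eq:Theta} the product of all the cosines is at least
$\kappa_\eta$. The superadditivity of the geometric mean gives
$\prod(1-t+t|\lambda|)\geq(1-t+t|\det M|^{1/d})^d$, and (2) follows.
\end{proof}

\subsection{Estimate from below}

\begin{proposition}\label{prop:slices}
Let $s_0\neq s_1$, $0<t<1$, and $a_0,a_1>0$. Let $\nu$ be a finite measure
on $Z$.
\begin{enumerate}
\item If $\nu$ is concentrated on $Z_{s_0}\cap Z_{s_1}^\circ$ and
$a_0\nu\leq\ma_{s_0}$, then
\[
  (1-t)^da_0\,\nu\leq\ma_{s_t}.
\]
\item If $\nu$ is concentrated on $Z_{s_0}^\circ\cap Z_{s_1}^\circ$ and
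$a_i\nu\leq\ma_{s_i}$ for $i=0,1$, then
\[
  \kappa_\eta\bigl((1-t)a_0^{1/d}+ta_1^{1/d}\bigr)^d\,\nu\leq\ma_{s_t}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a$ denote the constant in front of $\nu$ in the conclusion. By
Lusin's theorem and exhaustion we may assume that $\nu$ is concentrated on
a compact subset $A$ of the given set, and that $z\mapsto\ell_z$ is
continuous on $A$. Put $A_i=\ell^{s_i}(A)$ and
$\mu_i=(\ell^{s_i})_\#\nu$. Then $a_0\mu_0\leq\LL^d$, and in case (2) also
$a_1\mu_1\leq\LL^d$. Since $A\subset Z_{s_t}^\circ$, the map $\ell^{s_t}$
is injective on $A$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
  a\,(\ell^{s_t})_\#\nu\leq\LL^d .
\end{equation}

\emph{Step 1: approximation.} For $0<\varrho\leq1$ put
$v_i:=\varrho\,u(s_i,\cdot)$ and
\[
  c_\varrho(\xi,\xi'):=|s_0-s_1|^2+|\xi-\xi'|^2-|v_0(\xi)-v_1(\xi')|^2 .
\]
The cost $c_1$ is a restriction of $Q$ and is nonnegative. By
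Lemma~\ref{lem:leaves}(2), if $z\in A$ and $c_1(\xi,\ell_z(s_1))=0$, then
$\xi=\ell_z(s_0)$. Hence $\pi_1=(\ell^{s_0},\ell^{s_1})_\#\nu$ is the only
plan of cost zero, and it is the unique optimal plan for $c_1$. By
Theorem~\ref{the:ot}(2), optimal plans $\pi_\varrho$ for $c_\varrho$
converge to $\pi_1$ as $\varrho\to1$.

Let $\mu_t^\varrho$ be the image of $\pi_\varrho$ under the map
$p=(1-t)\xi+t\xi'$. Each $\ell_z$ is affine, so $\mu_t^\varrho$ converges
weakly to $(\ell^{s_t})_\#\nu$. Thus \eqref{eq:goal} follows once we show
that $a\mu_t^\varrho\leq\LL^d$ for every fixed $\varrho<1$.

\smallskip
\emph{Step 2: non-crossing.} Up to functions of a single variable,
\[
  c_\varrho(\xi,\xi')=-2\,(\xi,v_0(\xi))\cdot(\xi',-v_1(\xi')) .
\]
Let $\Gamma\subset A_0\times A_1$ be the support of $\pi_\varrho$. By
Theorem~\ref{the:ot}(1) the pairs
\begin{equation}\label{eq:pairs}
  \bigl((\xi,v_0(\xi)),\ (\xi',-v_1(\xi'))\bigr),
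  \qquad(\xi,\xi')\in\Gamma,
\end{equation}
form a cyclically monotone set. Let $\Delta$ denote the difference of a
quantity between two points of $\Gamma$. Then
$\Delta\xi\cdot\Delta\xi'\geq\Delta v_0\cdot\Delta v_1$, and therefore
\begin{align*}
  |\Delta p|^2&\geq|\Delta p|^2-|(1-t)\Delta v_0+t\Delta v_1|^2\\
  &\geq(1-\varrho^2)\bigl((1-t)^2|\Delta\xi|^2+t^2|\Delta\xi'|^2\bigr).
\end{align*}
So on $\Gamma$ we have $\xi=X(p)$ and $\xi'=Y(p)$, where $X$ and $Y$ are
Lipschitz functions on the compact set $E=p(\Gamma)$. We extend them to
Lipschitz maps on $\R^d$. Note that $X_\#\mu_t^\varrho=\mu_0$ and
$Y_\#\mu_t^\varrho=\mu_1$.

For every compact $E'\subset E$ the area formula gives
\[
  a_0\mu_t^\varrho(E')\leq a_0\mu_0(X(E'))\leq\LL^d(X(E'))
  \leq\int_{E'}|\det DX|\,dp .
\]
Hence $\mu_t^\varrho=f\LL^d$. The same argument applies to $Y$ in case
(2), so that almost everywhere
\begin{equation}\label{eq:area}
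  a_0f\leq|\det DX|,\qquad\text{and in case (2)}\quad a_1f\leq|\det DY| .
\end{equation}

\smallskip
\emph{Step 3: the derivative.} The following statements hold at almost
every point of $E$ at which $f>0$. By \eqref{eq:area} the matrix $DX$ is
invertible, and we put $M=DY\,DX^{-1}$. Since $(1-t)X+tY$ is the identity
on $E$,
\begin{equation}\label{eq:one}
  |\det DX|\,\bigl|\det((1-t)I+tM)\bigr|=1 .
\end{equation}
The maps $v_0\circ X$ and $v_1\circ Y$ are differentiable, and for all
$\zeta$ we have $|D(v_0\circ X)\zeta|\leq\varrho|DX\zeta|$ and
$|D(v_1\circ Y)\zeta|\leq\varrho|DY\zeta|$. So there are matrices
$D_0,D_1$ of norm at most $\varrho$ with
\[
  D(v_0\circ X)=D_0\,DX,\qquad D(v_1\circ Y)=D_1\,DY .
\]
By \eqref{eq:pairs}, Lemma~\ref{lem:sym} applies to $F=(X,v_0\circ X)$ and
$G=(Y,-v_1\circ Y)$. It shows that $DX^T(I-D_0^TD_1)DY$ is symmetric and
positive semidefinite. The same is then true of the congruent matrix
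$P=(I-D_0^TD_1)M$. Thus $M$ has the form \eqref{eq:M}.

In case (1), Lemma~\ref{lem:matrix}(1) together with \eqref{eq:area} and
\eqref{eq:one} gives $af\leq1$.

In case (2) both $\mu_0$ and $\mu_1$ are absolutely continuous. For
$\mu_t^\varrho$-almost every $p$ the maps $v_0$ and $v_1$ are therefore
differentiable at $X(p)\in A_0$ and $Y(p)\in A_1$, and we choose $D_0$ and
$D_1$ to be these derivatives. By Lemma~\ref{lem:rank} each of them has at
most $r$ singular values that exceed $\eta$. By \eqref{eq:area} the matrix
$DY$ is invertible, so $P$ is positive definite. Now
Lemma~\ref{lem:matrix}(2), \eqref{eq:one}, and \eqref{eq:area} yield
\[
  1\geq\kappa_\eta\bigl((1-t)|\det DX|^{1/d}+t|\det DY|^{1/d}\bigr)^d
  \geq af .\qedhere
\]
\end{proof}

\subsection{The conditional densities and the proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{the:main}(1)]
Throughout, `almost every $z$' refers to $\ma_{s_*}=\LL^d|_Z$.

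\smallskip
\emph{Step 1: absolute continuity.} Let $s\neq s_*$. For $i=1,2,\dots$ the
point $s_*$ lies strictly between $s$ and $s^{(i)}=s_*+(s_*-s)/i$. Since
$s_*\in\Int C_z$ for all $z$, the sets $Z^\circ_{s^{(i)}}$ cover $Z$. We
apply Proposition~\ref{prop:slices}(1) with $s_0=s$, $s_1=s^{(i)}$, and
$a_0=1$ to the restrictions of $\ma_s$ to subsets of $Z^\circ_{s^{(i)}}$
of finite measure. This shows that $\ma_s\ll\ma_{s_*}$. Let $g(s,\cdot)$
be the density. It is finite almost everywhere, and $g(s_*,\cdot)=1$.

The boundary of a convex set is a null set. By Fubini's theorem, for
almost every $s$ the set $\{z:s\in\partial C_z\}$ is null for
$\ma_{s_*}$, and hence for $\ma_s$. So $\ma_s$ is concentrated on
$Z_s^\circ$ for almost every $s$.

\smallskip
\emph{Step 2: pointwise inequalities.} Fix $s_0$, $s_1$, and $t$. We apply
Proposition~\ref{prop:slices} to the restrictions of $\ma_{s_*}$ to
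bounded sets on which $g(s_0,\cdot)\geq a_0$, and in case (2) also
$g(s_1,\cdot)\geq a_1$, with rational $a_0,a_1>0$. For almost every
$z\in Z_{s_0}^\circ\cap Z_{s_1}^\circ$ this gives
\begin{equation}\label{eq:g1}
  g(s_t,z)\geq(1-t)^dg(s_0,z)
\end{equation}
and, provided that $g(s_0,z)$ and $g(s_1,z)$ are positive,
\begin{equation}\label{eq:g2}
  g(s_t,z)\geq\kappa_\eta\bigl((1-t)g(s_0,z)^{1/d}
  +t\,g(s_1,z)^{1/d}\bigr)^d .
\end{equation}

\smallskip
\emph{Step 3: a continuous version.} Fix $s\neq s'$. For almost every $z$,
inequality \eqref{eq:g1} holds with $s_0=s$ and $s_t=s'$ for all rational
$t$ for which $s_0,s_1\in\Int C_z$. Suppose that
$\overline{B_R(s)}\subset\Int C_z$ and $|s-s'|\leq R/4$. We may then take
$t$ between $|s-s'|/R$ and $2|s-s'|/R$, and we find
\begin{equation}\label{eq:lip}
  g(s',z)\geq e^{-4d|s-s'|/R}\,g(s,z).
\end{equation}
For almost every $z$ this holds for all rational $s,s'$ at once. Since
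$g(s_*,z)=1$, the function $g(\cdot,z)$ is positive on
$\Q^k\cap\Int C_z$, and its logarithm is locally Lipschitz. It extends to
a positive, locally Lipschitz function $h_z$ on $\Int C_z$. By continuity,
$h_z$ satisfies \eqref{eq:g1} and \eqref{eq:g2} for all
$s_0,s_1\in\Int C_z$ and all $t$.

Now let $s$ be arbitrary. We apply \eqref{eq:lip} in both directions to
$s$ and to rational points $s'\to s$. This shows that $g(s,z)=h_z(s)$ for
almost every $z\in Z_s^\circ$.

\smallskip
\emph{Step 4: conclusion.} By Steps 1 and 3, formula \eqref{eq:fubini}
becomes
\[
  \int_\Omega f\,dx=\int_Z\int_{\Int C_z}f(s,\ell_z(s))\,h_z(s)\,ds\,dz .
\]
By the uniqueness of conditional measures, $\LL_{\Sl_z}$ is for almost
every $z$ a multiple of the image of $h_z\,ds$ under the affine map
$s\mapsto(s,\ell_z(s))$. This proves part (1) with $\kappa_\eta$ in place
of $\kappa$. The measure $\LL_\Sl$ and its continuous density do not
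depend on $\eta$. Letting $\eta\to0$ along a sequence gives
\eqref{eq:main}.
\end{proof}

\section{The optimality of the constant}\label{sec:sharp}

\subsection{The basic construction}
We first treat leaves of dimension one.

\begin{lemma}\label{lem:constr}
Let $D_0,D_1\in\R^{r\times d}$ have norm less than one, let $P$ be
symmetric and positive definite, and let $M$ be given by \eqref{eq:M}.
Then there are a $1$-Lipschitz map $u:\R^{1+d}\to\R^{1+r}$, a number
$R>0$, and a polynomial map $\psi(t,\xi)$ with the following properties.
\begin{enumerate}
\item $\psi$ is affine in $t$, $\psi(t,0)=(t,0)$, and $\psi$ is a
diffeomorphism from $(0,1)\times B_R(0)$ onto an open set $O$.
\item The segments $\psi((0,1),\xi)$ with $|\xi|<R$ lie in distinct leaves
of dimension one.
\item On almost every such segment, $h(\psi(t,\xi))$ is a constant
multiple of $J(t,\xi):=\det D\psi(t,\xi)$, and
$J(t,0)=\det((1-t)I+tM)$.
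\end{enumerate}
\end{lemma}

\begin{proof}
On $\R^d\times\R^r$ we use the bilinear form
$q((x,y),(x',y'))=x\cdot x'-y\cdot y'$. Put
\[
  T_0\xi=(\xi,D_0\xi),\qquad T_1\xi=(M\xi,D_1M\xi),\qquad
  T_t=(1-t)T_0+tT_1 .
\]
Then $q(T_0\xi,T_1\xi')=\xi\cdot P\xi'$. The forms $q(T_i\xi,T_i\xi')$,
$i=0,1$, are also symmetric and positive definite. For $t,t'\in[0,1]$ the
form $q(T_t\xi,T_{t'}\xi')$ is a convex combination of these three, so it
is symmetric and positive definite as well. Define
\begin{align*}
  b_t(\xi)&:=-q\bigl(T_t\xi,(T_1-T_0)\xi\bigr),\\
  \psi(t,\xi)&:=\bigl(t+\tfrac14b_t(\xi),\ (1-t)\xi+tM\xi\bigr),\\
  \chi(t,\xi)&:=\bigl(t-\tfrac14b_t(\xi),\ (1-t)D_0\xi+tD_1M\xi\bigr).
\end{align*}
Using $(t-t')(T_1-T_0)=T_t-T_{t'}$ and the symmetry, we compute
\begin{align*}
  &|\psi(t,\xi)-\psi(t',\xi')|^2-|\chi(t,\xi)-\chi(t',\xi')|^2\\
  &\quad=(t-t')\bigl(b_t(\xi)-b_{t'}(\xi')\bigr)
    +q(T_t\xi-T_{t'}\xi',\,T_t\xi-T_{t'}\xi')\\
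  &\quad=q(T_t\xi,T_{t'}\xi)+q(T_t\xi',T_{t'}\xi')-2q(T_t\xi,T_{t'}\xi')\\
  &\quad=q\bigl(T_t(\xi-\xi'),T_{t'}(\xi-\xi')\bigr).
\end{align*}
For $t,t'\in[0,1]$ this vanishes if $\xi=\xi'$ and is positive otherwise.
Hence $u(\psi(t,\xi)):=\chi(t,\xi)$ defines a $1$-Lipschitz map on
$\psi([0,1]\times\R^d)$. We extend it to $\R^{1+d}$ by Kirszbraun's
theorem.

Since $b_t$ is quadratic in $\xi$, we have $J(t,0)=\det((1-t)I+tM)$. This
does not vanish on $[0,1]$, by Lemma~\ref{lem:matrix}(1) and because $M$
is invertible. So $J>0$ on $[0,1]\times B_R(0)$ for small $R$. The
computation above shows that different segments are disjoint, and (1)
follows.

Each segment lies in a leaf. This leaf meets $O$ only in the segment,
because $Q>0$ between different segments. A convex set that meets an open
set in a segment is one-dimensional, which proves (2). Finally,
\[
  \int_Of\,dx=\int_{B_R(0)}\int_0^1f(\psi(t,\xi))\,J(t,\xi)\,dt\,d\xi ,
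\]
and (3) follows from the uniqueness of conditional measures.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{the:main}(2)]
We build $M$ from $2\times2$ blocks. Let $D_0,D_1$ have two columns, and
let $B=I-D_0^TD_1$. Let $B_s$ be the symmetric part of $B$, and let
$\pm w$ be the off-diagonal entries of its antisymmetric part. Define
$\theta\in[0,\pi/2)$ and $P$ by
\[
  \tan\theta=\frac{|w|}{\sqrt{\det B_s}},\qquad P=\frac{B_s}{\cos\theta}.
\]
The matrix $B_s^{-1/2}BB_s^{-1/2}$ is $1/\cos\theta$ times a rotation by
$\pm\theta$. So $M=B^{-1}P$ has the eigenvalues $e^{\pm i\theta}$, and
\[
  \det M=1,\qquad\det\frac{I+M}2=\cos^2\frac\theta2 .
\]
We use two kinds of blocks, with parameters $l\in(0,1)$ and
$\alpha\in(0,\pi/2)$.
\begin{enumerate}
\item[(I)] \emph{Two rows.} Let $D_0=lI$, and let $D_1$ be $l$ times the
rotation by $\alpha$. As $l\to1$ we have $\tan\theta\to\cot(\alpha/2)$.
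Letting $\alpha\to0$ brings $\theta$ arbitrarily close to $\pi/2$.
\item[(II)] \emph{One row.} Let $D_0=l(1,0)$ and
$D_1=l(\cos\alpha,\sin\alpha)$. As $l\to1$,
\[
  w^2\to\frac{\sin^2\alpha}4,\qquad
  \det B_s\to\frac{(1-\cos\alpha)(3-\cos\alpha)}4,\qquad
  \tan^2\theta\to\frac{1+\cos\alpha}{3-\cos\alpha}.
\]
Letting $\alpha\to0$ brings $\theta$ arbitrarily close to $\pi/4$.
\end{enumerate}
Take $\lfloor j/2\rfloor$ blocks of kind (I), and one block of kind (II)
if $j$ is odd. Together they use $j\leq r$ rows and
$2\lceil j/2\rceil\leq d$ columns. We complete $D_0$ and $D_1$ by zeros
and $P$ by the identity. For suitable $l$ and $\alpha$ we obtain
\[
  \det M=1,\qquad\det\frac{I+M}2<\kappa' .
\]
Let $u$ and $\psi$ be given by Lemma~\ref{lem:constr}. By continuity there
is a $\tau\in(0,\frac12)$ such that
\[
  J(\tfrac12,\xi)<\kappa'\sqrt{J(\tau,\xi)\,J(1-\tau,\xi)}
\]
for all small $\xi$. This is \eqref{eq:fail} for $k=1$, with
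$x_0=\psi(\tau,\xi)$ and $x_1=\psi(1-\tau,\xi)$.

For general $k$ we use the map $(x,x')\mapsto(u(x),x')$ from
$\R^{1+d}\times\R^{k-1}=\R^n$ to $\R^{1+r}\times\R^{k-1}=\R^m$. Its leaves
are the sets $\Sl\times\R^{k-1}$, and their densities are $h(x)$.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{The geometric basis for twisting}
The direction field of the rays of a scalar function is a gradient, and
this rules out twisting. For a smooth vector-valued map the direction of a
ray is $\sum_i\tau_i\nabla u_i$, where $\tau$ is the direction of the
image of the ray. If $\tau$ varies from ray to ray, this field need not be
a gradient. Theorem~\ref{the:main} measures this freedom: each target
dimension that the leaf does not use allows a twist of $\pi/4$, and no
pair of eigenvalues can take up more than $\pi/2$.

\subsection{The examples are optimal potentials}
In localization, $u$ arises as a maximizer of $\int f\cdot w\,dx$ among
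$1$-Lipschitz maps $w$, for a vector field $f$ of mean zero. The maps of
Lemma~\ref{lem:constr} are of this kind. Let $\varphi\geq0$ be smooth with
compact support in $(0,1)\times B_R(0)$, and let
$\tau(\xi)=\partial_t\chi/|\partial_t\chi|$. Define $f$ by
$f\circ\psi=-\partial_t\varphi\,\tau/J$ on $O$ and $f=0$ elsewhere. Then
\[
  \int f\cdot w\,dx=\iint\varphi\,\tau\cdot\partial_t(w\circ\psi)\,dt\,d\xi
  \leq\iint\varphi\,|\partial_t\psi|\,dt\,d\xi ,
\]
with equality for $w=u$. The field $f$ even has mean zero on every leaf.
The failure of concavity is thus independent of the failure of mass
balance found in \cite{Ci2}.

\subsection{Connections to other work: disintegration and transport}
Absolute continuity can fail for general partitions into segments, as the
examples of Larman~\cite{La} and of Ambrosio, Kirchheim, and
Pratelli~\cite{AKP} show. The method of proving it through a contraction
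estimate between parallel slices goes back to Bianchini and
Gloyer~\cite{BG}. Caravenna and Daneri~\cite{CD} applied it to the faces
of a convex function. These authors approximate the segments by finitely
many cones, where we use the costs $c_\varrho$.

The Lipschitz parametrization of an optimal plan is Minty's
device~\cite{Min}; see also \cite{MPW}. Bounding interpolated densities
through the eigenvalues of a Jacobian is the method of McCann~\cite{Mc}.
Quadratic transport within rays was used to obtain concavity
in~\cite{CM}.

\subsection{Connections to other work: approximate concavity}
Inequality \eqref{eq:main} is a quasi curvature-dimension condition of the
kind introduced by E.~Milman~\cite{Mi} for sub-Riemannian spaces, and the
comparison with a concave envelope follows his approach. The dyadic
argument in Corollary~\ref{cor:comp} is familiar from the stability theory
of convex functions~\cite{Ch}. Step~1 of Lemma~\ref{lem:matrix} is an
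instance of the known majorization of the arguments of eigenvalues by the
phases of a sectorial matrix; see \cite{WCKQ}.

\subsection{Generalizations}
Two questions remain open.
\begin{itemize}
\item Klartag also raised the possibility of a version for maps between
Riemannian manifolds. Our proof uses that $Q$ is a quadratic form on the
graph of $u$, and it does not cover that case.
\item The constant $\Lambda$ in Corollary~\ref{cor:comp} is optimal for
$k=1$. For $k\geq2$ we do not know whether the factor
$\lceil\log_2(k+1)\rceil$ in its exponent is needed.
\end{itemize}

\end{document}
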